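\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Exposure Orders on Surfaces: Classification and Cancellation of Projective Modules over Surface Group Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a field and $\Gamma=\langle S\mid w\rangle$ the fundamental group of a closed surface of Euler characteristic $\chi\le0$. We solve Serre's problem for $K[\Gamma]$. Every finitely generated projective module is either free or isomorphic to an explicit module $P(M)$, where $M$ is a finite-dimensional irreducible representation of the free group on $S$ in which $w-1$ has rank one. When $\chi<0$ the two alternatives exclude each other. We deduce a cancellation theorem: the direct sum of any two nonzero finitely generated projective modules is free. Every such module also becomes free over each proper subgroup of finite index, and in the orientable case those of even rank are free.

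The proof uses orders that resemble the exposure orders of free group algebras. We present a projective module by a diagram of vector spaces whose vertices and faces both admit an exposure order, and show that a smallest such diagram either is a local system with one puncture or has no vertices and no faces.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a field and $\Sigma$ a closed connected surface, orientable or not, of Euler characteristic $\chi\le0$. Put $n=2-\chi$, and obtain $\Sigma$ from a $2n$-gon by gluing its sides in pairs so that all corners become one point. The boundary of the polygon reads a word $w$ in a free group $F$ with basis $S$ of size $n$. Thus $\Gamma:=\pi_1(\Sigma)=F/N$, where $N$ is the normal closure of $w$. Our subject is the group algebra $\A:=K[\Gamma]$.

Serre's problem for a ring asks what its finitely generated projective modules are. The group of a surface with boundary is free, and there all projective modules are free by the theorem of Cohn and Lewin \cite{Cohn64,Lewin} (see Bass \cite{Bass} for integer coefficients). They are also free for the torus \cite{Swan}, while non-free ones occur for the Klein bottle group \cite{Artamonov}.

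For $\chi<0$, earlier results are of two kinds. The first is stable. Projective $\A$-modules are stably free \cite{Waldhausen,HLA}, and Henneke and L\'opez-\'Alvarez \cite{HLA} showed that $\A$ is a Sylvester domain exactly when they are all free. The second concerns few generators. Avramidi \cite{Avramidi} proved that two-generator ideals are free in high genus, and Avramidi and Delzant \cite{AD} extended this to $k$ generators when the genus is large in terms of $k$. On a fixed surface, these results reach only boundedly many generators, and they do not bound the number of free summands needed to make a projective module free.

We describe the projective modules of all ranks, for every $\Sigma$ and every $K$, and show that one free summand always suffices.

\subsection{The Classification}

Let $M$ be a finite-dimensional $K[F]$-module, and $M^w$ the subspace fixed by $w$. The homology group $H_1(N;M)$ is an $\A$-module. Explicitly, it is the kernel of the map
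\[
\bigoplus_{x\in S}\A\otimes M\longrightarrow\A\otimes M
\]
that sends $1\otimes m$ in the summand of $x$ to $x\otimes m-1\otimes xm$. Carrying a vector of $M^w$ along the word $w$ produces an element of this kernel.

\begin{defn}\label{def:PM}
\textbf{(The Module $P(M)$)} Let $P(M)$ be the quotient of $H_1(N;M)$ by the submodule generated by the image of $H_1(\langle w\rangle;M)=M^w$. We call $M$ a \emph{pseudo-reflection module} if it is irreducible and $w-1$ acts on it with rank one.
\end{defn}

For a pseudo-reflection module $M$, the module $P(M)$ is stably free of rank $1+|\chi|\dim M$ (Proposition \ref{prop:PM}). Our main result is that there are no other sources of non-free projective modules.

\begin{thm}\label{thm:main}
\textbf{(Classification)} Every finitely generated projective $\A$-module is free or isomorphic to $P(M)$ for some pseudo-reflection module $M$.
\end{thm}

This parallels the Calogero--Moser correspondence of Berest and Wilson \cite{BW}, in which the ideal classes of the first Weyl algebra are described by pairs of matrices that satisfy its defining relation up to an error of rank one. That correspondence was extended to curves by Berest and Chalykh \cite{BC} and to quantum tori by Berest, Ramadoss and Tang \cite{BRT}, and it suggested the form of our answer. The rings in those works are Noetherian, whereas $\A$ is not when $\chi<0$.

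\subsection{Cancellation}

By a theorem of Stafford \cite{Stafford}, projective modules of rank at least two over a Weyl algebra are free. Over $\A$ the role of the rank is taken by the number of summands.

\begin{thm}\label{thm:cancel}
\textbf{(Cancellation)} If $P$ and $P'$ are nonzero finitely generated projective $\A$-modules, then $P\oplus P'$ is free. In particular, $P\oplus\A$ is free.
\end{thm}

\begin{cor}\label{cor:ranks}
Let $P$ be a finitely generated projective $\A$-module of rank $r$.
\begin{enumerate}
\item $P$ is free unless $r=1+d|\chi|$ for some $d\ge1$. If $\Sigma$ is orientable of genus $g$, then $P$ is free whenever $r$ is even or $r\le4g-4$.
\item The restriction of $P$ to any proper subgroup of finite index is free.
\end{enumerate}
\end{cor}

\subsection{Sharpness}

To see that nothing can be removed from the list in Theorem \ref{thm:main}, we prove the following complement.

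\begin{thm}\label{thm:sharp}
Suppose that $\chi<0$, and let $M$ be a pseudo-reflection module. Then every nonzero homomorphism $P(M)\to\A$ is injective. In particular, $P(M)$ is indecomposable and not free.
\end{thm}

Hence, for $\chi<0$, the non-free finitely generated projective $\A$-modules are \emph{exactly} the modules $P(M)$. Pseudo-reflection modules exist over every field in every dimension $d\ge3$ (Example \ref{exa:M}). For comparison, Nicholson \cite{Nicholson} obtained non-free stably free modules of any prescribed rank over integral group rings by letting the group grow with the rank.

\subsection{Exposure Orders}

An \emph{exposure order} on a free group, in the sense of Seidel \cite{Seidel}, is a well-order in which each word comes after its prefixes. Building on Lewin \cite{Lewin} and Rosenmann \cite{Rosenmann}, Seidel showed that such an order suffices to produce bases of ideals, with no compatibility with multiplication. Canonical objects are singled out by minimality, and the order can be chosen to suit the object. The orders defined below resemble these and take their name from them, and Section \ref{sec:heads} borrows the use of head terms for a non-invariant order.

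We encode an $\A$-module by vector spaces attached to the vertex, the edges and the face of $\Sigma$. An exposure order on the vertices lists a basis in which each vector is joined by an edge to the span of the earlier ones. A surface has a dual cell structure, so one can ask for an exposure order on the faces as well. Every stably free module has a presentation admitting both orders (Proposition \ref{prop:exist}). We fix neither order, and take a smallest such presentation. Cancelling the first vertex of any vertex order must then destroy all face orders, and vice versa. The heart of the paper, Lemma \ref{lem:blocked}, shows that this deadlock can only be caused by a local system on the once-punctured surface.

Our diagrams are cellular cosheaves, and are two-dimensional relatives of Friedman's sheaves on graphs \cite{Friedman}. The moves on them are linear versions of Whitehead's collapses and Stallings' folds \cite{Stallings}, and their construction starts from Higman's linearization \cite{Higman}. The proof of Theorem \ref{thm:sharp} uses head terms and an analog of Rosenmann's orbit reduction, together with extremal points in the hyperbolic plane in the spirit of Delzant \cite{Delzant} and Bowditch \cite{Bowditch}.

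\subsection{Notation and Scope}

Modules are left modules, and unadorned tensor products are over $K$. The rank of a projective module $P$ is $\dim_K(K\otimes_\A P)$. Beyond standard topology and hyperbolic trigonometry, we rely on one external result.

\begin{thm}[{\cite[Theorems A and B]{HLA}}]\label{thm:stable}
If a group $G$ has a free normal subgroup with infinite cyclic quotient, then every finitely generated projective $K[G]$-module is stably free.
\end{thm}

This applies to $\Gamma$, since an infinite cyclic cover of $\Sigma$ is a noncompact surface and so has a free fundamental group.

Two questions are not settled here. We do not determine when $P(M)\cong P(M')$, beyond the fact that this forces $\dim M=\dim M'$ when $\chi<0$. We also make no claim about $\mathbb{Z}[\Gamma]$.

\subsection{Paper Organization}

Section \ref{sec:prelim} introduces linear complexes, their moves and their exposure orders. Section \ref{sec:minimal} determines the minimal complexes and proves Theorems \ref{thm:main} and \ref{thm:cancel} and Corollary \ref{cor:ranks}. Section \ref{sec:heads} proves Theorem \ref{thm:sharp}, and is independent of Section \ref{sec:minimal}.

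\section{Preliminary Concepts}\label{sec:prelim}

\subsection{Linear Complexes}

Write $w=w_1\cdots w_{2n}$, with $w_j=x(j)^{\varepsilon_j}$, $x(j)\in S$ and $\varepsilon_j=\pm1$. The \emph{sides} of the polygon are indexed by $j\in\mathbb{Z}/2n$, and $j'$ denotes the other side labeled $x(j)$. \emph{Corner} $j$ lies between sides $j$ and $j+1$. Each edge $x\in S$ has an initial \emph{end} $(x,-)$ and a terminal end $(x,+)$. Side $j$ meets the end $(x(j),\varepsilon_j)$ at corner $j$, and the end $(x(j),-\varepsilon_j)$ at corner $j-1$.

In this way every side joins two corners, and so does every end. That $\Sigma$ is a surface with one face and one vertex is expressed by the following fact:
\begin{equation}\label{eq:cycles}
\text{\emph{the sides form a single cycle through all the corners, and so do the ends.}}
\end{equation}
The first cycle is the boundary of the face and the second is the link of the vertex.

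\begin{defn}
\textbf{(Linear Complex)} A \emph{linear complex} $C$ consists of finite-dimensional vector spaces $V$ (\emph{faces}), $E_x$ for $x\in S$ (\emph{edges}) and $U$ (\emph{vertices}), with linear maps $a_j\colon V\to E_{x(j)}$ and $\tau_x^\pm\colon E_x\to U$ such that, for every corner $j$,
\[
\kappa_j:=\tau_{x(j)}^{\varepsilon_j}\,a_j=\tau_{x(j+1)}^{-\varepsilon_{j+1}}\,a_{j+1}.
\]
We call $\kappa_j\colon V\to U$ the \emph{corner maps}, and $\tau_x^\pm e$ the \emph{ends} of $e\in E_x$. The \emph{size} of $C$ is $\dim U+\dim V$.
\end{defn}

Morphisms, subcomplexes and quotients are defined space by space. To $C$ we attach the chain complex of free modules
\[
\A\otimes V\xrightarrow{\ \partial_2\ }\bigoplus_{x\in S}\A\otimes E_x\xrightarrow{\ \partial_1\ }\A\otimes U,
\]
\[
\partial_1(1\otimes e)=x\otimes\tau_x^+e-1\otimes\tau_x^-e,\qquad
\partial_2(1\otimes v)=\sum_j\varepsilon_j\,q_j\otimes a_jv.
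\]
Here $q_j=w_1\cdots w_{j-1}$ if $\varepsilon_j=1$, and $q_j=w_1\cdots w_j$ otherwise. The sum $\partial_1\partial_2(1\otimes v)$ telescopes to zero. We denote the homology by $H_*(C)$. Short exact sequences of linear complexes give long exact sequences in homology.

Let $Q(C)$ be the $K[F]$-module generated by $U$ subject to the relations $x\cdot\tau_x^+e=\tau_x^-e$. Then $H_0(C)=\A\otimes_{K[F]}Q(C)$.

\begin{rem}\label{rem:dual}
\textbf{(Duality)} Transposing all maps gives a diagram $C^*$ with face space $U^*$, edge spaces $E_x^*$ and vertex space $V^*$. It is a linear complex for the dual cell structure, in which sides and ends trade places and \eqref{eq:cycles} still holds. Every linear-algebraic statement that we prove from \eqref{eq:cycles} therefore has a valid dual.
\end{rem}

\subsection{Elementary Moves}

\begin{defn}
\textbf{(Vertex Moves \& Face Moves)}
\begin{enumerate}
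\item A vector $e\in E_x$ is \emph{half-open} if exactly one of its ends is zero. Together with its nonzero end it spans a subcomplex, and we denote the quotient by $C/e$.
\item A functional $\lambda\in E_x^*$ is \emph{free} if $\lambda a_j\ne0$ and $\lambda a_{j'}=0$ for one of the two sides $j$ labeled $x$. Replacing $E_x$ by $\ker\lambda$ and $V$ by $\ker\lambda a_j$ gives a subcomplex $C^\lambda$.
\end{enumerate}
\end{defn}

The free functionals of $C$ are the half-open edges of $C^*$, and $(C^\lambda)^*=C^*/\lambda$. Each move lowers the size by one. It also preserves homology, because the chain complex of the discarded part is a map $\A\to\A$ given by a unit.

\subsection{Exposure Orders}

\begin{defn}
\textbf{(Exposure Orders)} An \emph{exposure order on the vertices} of $C$ is an ordered basis $u_1,\dots,u_d$ of $U$ such that each $u_k$ is an end of an edge vector whose other end lies in the span of $u_1,\dots,u_{k-1}$. If one exists, $C$ is \emph{vertex-exposable}. We call $C$ \emph{face-exposable} if $C^*$ is vertex-exposable, and \emph{exposable} if both hold.
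\end{defn}

We describe the obstructions to these orders. A subspace $U_0\subseteq U$ is \emph{saturated} if $(\tau_x^+)^{-1}U_0=(\tau_x^-)^{-1}U_0$ for all $x$. A subspace $V_0\subseteq V$ is \emph{tight} if $a_jV_0=a_{j'}V_0$ for all $j$. Taking annihilators exchanges the two notions, and a sum of tight subspaces is tight.

\begin{claim}\label{cl:exposable}
The following are equivalent: (1) $C$ is vertex-exposable; (2) $Q(C)=0$; (3) the only saturated subspace is $U$. Dually, $C$ is face-exposable if and only if the only tight subspace is $0$.
\end{claim}

\begin{proof}
Given an exposure order, each $u_k$ vanishes in $Q(C)$ by induction on $k$, so (1) implies (2).

If $U_0$ is saturated, then $\tau_x^+e\mapsto\tau_x^-e$ is a well-defined isomorphism between two subspaces of $U/U_0$. Extending these isomorphisms to automorphisms makes $U/U_0$ a quotient module of $Q(C)$. So (2) implies (3).

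Under (3), if the span of $u_1,\dots,u_{k-1}$ is proper, then some edge vector has exactly one end in it. Take $u_k$ to be the other end.
\end{proof}

\begin{claim}\label{cl:closure}
Face-exposability passes to subcomplexes, vertex-exposability passes to quotients, and both pass to extensions.
\end{claim}

\begin{proof}
A tight subspace of a subcomplex is tight in $C$, and a tight subspace of $C$ has tight image in every quotient. This gives the assertions on faces. The others are dual.
\end{proof}

\begin{lem}\label{lem:stablyfree}
If $C$ is face-exposable and $H_0(C)=0$, then $H_2(C)=0$ and $H_1(C)$ is stably free of rank $\sum_x\dim E_x-\dim U-\dim V$. In particular, this holds for exposable $C$.
\end{lem}

\begin{proof}
If $V\neq0$ then $V$ is not tight, so there is a free functional. The corresponding move preserves the hypotheses, the homology and the alternating sum. We may thus assume that $V=0$, and then $\partial_1$ is a surjection between free modules.
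\end{proof}

\subsection{Pseudo-Reflection Modules}

For a finite-dimensional $K[F]$-module $M$, let $C(M)$ be the linear complex with $U=E_x=M$, $\tau_x^+=\mathrm{id}$, $\tau_x^-=x$, $V=M^w$, and corner maps $\kappa_j=(w_1\cdots w_j)^{-1}$. These data determine the $a_j$. Then $H_1(C(M))=P(M)$, and $H_0(C(M))$ is the space of coinvariants $M_N$.

\begin{prop}\label{prop:PM}
If $M$ is a pseudo-reflection module of dimension $d$, then $M_N=0$ and $P(M)$ is stably free of rank $1+d|\chi|$.
\end{prop}

\begin{proof}
The space $M_N$ is a proper quotient module of $M$, so it is zero. Let $V_0\subseteq M^w$ be tight. Two corners joined by an end have the same image $\kappa_jV_0$, so by \eqref{eq:cycles} all these images equal $\kappa_0V_0=V_0$. As $\kappa_{j-1}=w_j\kappa_j$, the subspace $V_0$ is a proper submodule of $M$, hence zero. By Lemma \ref{lem:stablyfree}, $P(M)$ is stably free of rank $nd-d-(d-1)$.
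\end{proof}

\begin{example}\label{exa:M}
We give examples with $\chi<0$.
\begin{enumerate}
\item Let $w=a^2b^2c^2$ and $\alpha\in K^\times$ with $\alpha^2\ne1$. The character $a\mapsto\alpha$, $b,c\mapsto1$ is a pseudo-reflection module $M$, and $P(M)$ is the module of left relations among $a-\alpha$, $b-1$ and $c-1$.
\item Every surface with $\chi<0$ has a relator of the form $[a,b]c^2\cdots$ or $[a,b][c,c']\cdots$. Let $M$ have basis $m_1,\dots,m_d$, where $d\ge3$. Let $b$ send $m_k$ to $m_{k+1}$ cyclically, and let $c$ send $m_1$ to $m_1+m_2$. In the first case let $c$ also swap $m_2$ and $m_3$, and in the second let $c'$ swap $m_2$ and $-m_3$. All unspecified actions are trivial.

In both cases $w$ sends $m_1$ to $m_1+m_2+m_3$ and fixes the other basis vectors. A nonzero submodule is $b$-invariant, so it contains a vector not fixed by $w$. It therefore contains $m_2+m_3$, then $m_1+m_2$, then $m_1$, and so equals $M$.
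\end{enumerate}
\end{example}

\section{Minimal Complexes}\label{sec:minimal}

\subsection{Exposing a Projective Module}

\begin{prop}\label{prop:exist}
Every finitely generated stably free $\A$-module $P$ is isomorphic to $H_1(C)$ for some exposable linear complex $C$.
\end{prop}

\begin{proof}
Given a complex, a vector $u\in U$ and a letter $y\in S\cup S^{-1}$, we may adjoin a new vertex vector $u'$ and a new edge vector with ends $u$ and $u'$, whose relation in $Q$ is $u'=yu$. We call this \emph{growing a leaf}. It changes neither $H_*$ nor $Q$, nor the tight subspaces. By growing leaves, we can bring any finitely many elements of $Q$ into the image of $U$.

Write $P$ as the kernel of a surjection $\theta\colon\A^k\to\A^l$. Start from the complex with $U=K^l$ and no edges or faces, which has $H_0=\A^l$. Grow leaves until the images under $\theta$ of the $k$ basis vectors are represented by vertex vectors. For each of these, adjoin an edge vector having it as initial end and $0$ as terminal end. By the long exact sequence, the resulting complex $C$ has $H_1(C)\cong P$ and $H_0(C)=0$. It has no faces, so it is face-exposable.

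Since $Q(C)$ is finitely generated and $\A\otimes_{K[F]}Q(C)=0$, the module $Q(C)$ is generated by finitely many elements of the form $(w-1)z$. We kill these one at a time.

Represent $z$ by $u_0\in U$. Grow leaves $u_1,\dots,u_{2n-1}$ with edges $e_1,\dots,e_{2n-1}$, where $e_j$ imposes $u_{j-1}=w_ju_j$. Then adjoin an edge vector $e_{2n}$ imposing $u_{2n-1}=w_{2n}u_0$, and a face vector $v$ with $a_jv=e_j$ for all $j$. The effect on $Q$ is to add the relation $(w-1)z=0$.

Let $\lambda$ be the coefficient of $e_{2n}$. It is a free functional, and its move undoes the last step, so the homology is unchanged. A tight subspace is annihilated by $\lambda a_{2n}$, so it lies in the previous face space and is zero. After finitely many such steps $Q=0$, and the complex is exposable by Claim \ref{cl:exposable}.
\end{proof}

\begin{defn}
\textbf{(Minimal Complex)} An exposable complex $C$ is \emph{minimal} if no exposable complex of smaller size has first homology isomorphic to $H_1(C)$.
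\end{defn}

\begin{defn}
\textbf{(Blocked Moves)} For a half-open edge $e$, let $V_e\subseteq V$ be the largest tight subspace of $C/e$. We say that $e$ is \emph{blocked} if $V_e\ne0$. A free functional is \emph{blocked} if it is blocked as a half-open edge of $C^*$.
\end{defn}

If $C$ is exposable and $e$ is not blocked, then $C/e$ is exposable by Claims \ref{cl:exposable} and \ref{cl:closure}. The same holds for face moves. Hence \emph{in a minimal complex, all half-open edges and all free functionals are blocked}.

\subsection{What Blocks a Move}

\begin{defn}
\textbf{(Closed Complex \& Excess)} A linear complex is \emph{closed} if all its corner maps are bijective. In that case put $d=\dim U=\dim V$ and $\sigma_x=\dim E_x-d\ge0$. The \emph{excess} of the complex is $s=\sum_x\sigma_x$.
\end{defn}

One may think of a closed complex as a local system of rank $d$ with $s$ punctures placed on the edges. Kernels, images and cokernels of morphisms between closed complexes are closed, and so are extensions. The excess is additive in short exact sequences. If $s=0$, then all the maps $a_j$ and $\tau_x^\pm$ are bijective, so $V$ is tight and $0$ is saturated.

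Let $C$ be face-exposable and let $e\in E_y$ be blocked. Since $V_e$ is tight in $C/e$ but not in $C$, we can name the two sides labeled $y$ as $i$ and $i'$ so that $a_iV_e\not\subseteq a_{i'}V_e$. We call $i$ the \emph{exceptional side}. Then
\begin{equation}\label{eq:L}
a_iV_e+a_{i'}V_e=a_iV_e+Ke=a_{i'}V_e\oplus Ke,
\end{equation}
while $a_jV_e=a_{j'}V_e$ for the sides with other labels.

\begin{lem}\label{lem:closedsub}
In this situation, suppose that $a_jV_e$ contains no half-open edge for any $j\ne i$. Then $V_e$ generates a closed subcomplex $C_e$ of excess one which contains $e$, and $C/C_e$ is face-exposable.
\end{lem}

\begin{proof}
Let $j\ne i$ and $v\in V_e$. The ends of $a_jv$ are $\kappa_{j-1}v$ and $\kappa_jv$, so by assumption one vanishes if and only if the other does. By \eqref{eq:cycles}, the sides other than $i$ connect all the corners. Hence all corner maps have the same kernel $V_0$ on $V_e$.

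We claim that $V_0$ is tight in $C$. Let $v\in V_0$ and let $j$ be any side. Then $a_jv=a_{j'}v'+ce$ for some $v'\in V_e$ and $c\in K$, where the last term is absent unless $x(j)=y$. Apply an end map that kills this term. We find that a corner of $v'$ vanishes, so $v'\in V_0$. Applying the other end map now gives $c=0$. This proves the claim. So $V_0=0$, and the corner maps are injective on $V_e$.

Next, let $\tau$ be any end map other than the one that is nonzero on $e$, and let $j,j'$ be the sides with the corresponding label. By \eqref{eq:L}, $\tau a_jV_e=\tau a_{j'}V_e$. By \eqref{eq:cycles}, these ends connect all the corners, so the images $\kappa_jV_e$ all equal a single subspace $U_e$. The spaces $V_e$, $a_jV_e+a_{j'}V_e$ and $U_e$ therefore form a closed subcomplex $C_e$. By \eqref{eq:L}, it contains $e$ and has excess one.

Finally, let $V'\supseteq V_e$ be the preimage of a tight subspace of $C/C_e$. Modulo $e$, each edge space of $C_e$ is the image of $V_e$ under either of its two sides. So $V'$ is tight in $C/e$, and $V'=V_e$ by maximality.
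\end{proof}

\begin{lem}\label{lem:blocked}
Let $C$ be face-exposable. Suppose that it has half-open edges and that all of them are blocked. Choose a half-open edge $e$ for which $\dim V_e$ is least. Then Lemma \ref{lem:closedsub} applies to $e$, and all half-open edges of $C/C_e$ are blocked.
\end{lem}

\begin{proof}
Let $i$ be the exceptional side, and suppose toward a contradiction that $f\in a_jV_e$ is half-open for some $j\ne i$. Modulo $e$, the vector $f$ lies in both $a_jV_e$ and $a_{j'}V_e$. Since $V_f$ is tight modulo $f$, the sum $V_e+V_f$ is tight modulo $e$. Thus $V_f\subseteq V_e$, and the choice of $e$ gives $V_f=V_e$.

So $V_e$ is tight modulo $f$. If $x(j)\neq y$, this yields $a_iV_e=a_{i'}V_e$. If $j=i'$, it yields $a_iV_e\subseteq a_{i'}V_e+Kf=a_{i'}V_e$. Both contradict the choice of $i$. Hence Lemma \ref{lem:closedsub} applies.

Now let $\bar f$ be a half-open edge of $C/C_e$. The end maps of $C_e$ are onto $U_e$, so $\bar f$ lifts to a half-open edge $f$ of $C$ that lies outside $C_e$. The image of $V_f$ in $V/V_e$ is tight modulo $\bar f$, and it remains to see that this image is nonzero. If $V_f\subseteq V_e$, then all the spaces $a_jV_f$ lie in $C_e$, which meets $Kf$ trivially. Then $V_f$, being tight modulo $f$, is tight in $C$. This is impossible, since $V_f\ne0$.
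\end{proof}

\begin{prop}\label{prop:closed}
Every minimal complex is closed.
\end{prop}

\begin{proof}
We first show, by induction on $\dim U$, that an exposable complex whose half-open edges are all blocked has a closed subcomplex containing $U$. This is clear for $U=0$. Otherwise, the first step of an exposure order provides a half-open edge. Choose $e$ as in Lemma \ref{lem:blocked}. The quotient $C/C_e$ is exposable, has fewer vertices, and all its half-open edges are blocked. So it has a closed subcomplex containing all its vertices. The preimage of that subcomplex in $C$ is closed and contains $U$.

For a minimal $C$ this gives $\dim U\le\dim V$. The free functionals of $C$ are blocked too, so the same argument applied to $C^*$ gives $\dim V\le\dim U$. The closed subcomplex therefore contains both $U$ and $V$, and the corner maps of $C$ are bijective.
\end{proof}

\subsection{The Excess of a Minimal Complex}

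\begin{lem}\label{lem:split}
Let $C$ be minimal, and let $C_1\subseteq C$ be a closed subcomplex of excess one with face space $V_1\ne0$. Then $C_1$ is a direct summand of $C$.
\end{lem}

\begin{proof}
Since $V_1$ is not tight, there is a label $y$, with sides $i$ and $i'$, such that $a_iV_1\not\subseteq a_{i'}V_1$. If $a_{i'}v$ lies in $C_1$, then so does a corner of $v$. Both complexes are closed, so this forces $v\in V_1$. Hence $a_iV_1\not\subseteq a_{i'}V$, and some $\lambda\in E_y^*$ vanishes on $a_{i'}V$ but not on $a_iV_1$. This is a free functional of $C$, so it is blocked.

In a closed complex, no side of a face is half-open. So Lemma \ref{lem:closedsub} applies to the half-open edge $\lambda$ of $C^*$. Transposing, we obtain a closed quotient $C\to\bar C$ of excess one through which $\lambda$ factors.

Consider the composite $C_1\to\bar C$. The functional $\lambda$ shows that the face space of its image is not tight, so the image has positive excess. By additivity, the kernel and the cokernel have excess zero. The kernel is face-exposable and its face space is tight, so it vanishes. The cokernel is vertex-exposable and its zero subspace is saturated, so it vanishes too. Thus $C_1\to\bar C$ is an isomorphism, and $C=C_1\oplus\ker(C\to\bar C)$.
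\end{proof}

\begin{lem}\label{lem:ext}
Let $C_1,C_2$ be closed complexes, with invariants $d_k$, $\sigma_{k,x}$ and $s_k$. If
\[
\Delta:=(n-2)d_1d_2+d_1s_2+d_2s_1-\sum_x\sigma_{1,x}\sigma_{2,x}>0,
\]
then there is a non-split extension $0\to C_1\to\widetilde C\to C_2\to0$.
\end{lem}

\begin{proof}
Put block upper triangular maps on the direct sums of the spaces of $C_1$ and $C_2$. The off-diagonal blocks are a map $V_2\to E_{1,x(j)}$ for each side and a map $E_{2,x}\to U_1$ for each end. They form a vector space of dimension $4nd_1d_2+2d_2s_1+2d_1s_2$. Each of the $2n$ corners imposes a homogeneous linear equation with values in $\Hom(V_2,U_1)$. So the extensions form a subspace of dimension at least
\[
2nd_1d_2+2d_2s_1+2d_1s_2.
\]
The split extensions are those obtained from the direct sum by a unipotent change of coordinates. They form the image of a linear map from
\[
\Hom(V_2,V_1)\oplus\Hom(U_2,U_1)\oplus\bigoplus_x\Hom(E_{2,x},E_{1,x}),
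\]
a space of dimension $(n+2)d_1d_2+d_1s_2+d_2s_1+\sum_x\sigma_{1,x}\sigma_{2,x}$. The first number exceeds the second by $\Delta$.
\end{proof}

\begin{prop}\label{prop:excess}
A minimal complex with $U\ne0$ has excess one.
\end{prop}

\begin{proof}
Such a complex $C$ has a half-open edge, which is blocked. By Lemmas \ref{lem:blocked} and \ref{lem:split}, $C=C_1\oplus C_2$, where $C_1$ is closed with $d_1\ge1$ and $s_1=1$. Let $y$ be the label with $\sigma_{1,y}=1$. Both summands are closed and exposable. Suppose that $C_2\ne0$.

If $d_2\ge1$, then $\Delta\ge d_1s_2+d_2-\sigma_{2,y}>0$. If $d_2=0$, then $C_2$ consists of edge vectors alone, and moving them to a label other than $y$ changes neither the size nor the homology. After doing so, $\Delta=d_1s_2>0$.

In both cases Lemma \ref{lem:ext} gives a non-split extension $\widetilde C$. It is exposable by Claim \ref{cl:closure}. By Lemma \ref{lem:stablyfree}, the sequence
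\[
0\to H_1(C_1)\to H_1(\widetilde C)\to H_1(C_2)\to0
\]
is exact and its last term is projective. So $H_1(\widetilde C)\cong H_1(C)$. Since $\widetilde C$ has the same size as $C$, it is minimal. By Lemma \ref{lem:split}, $C_1$ is a direct summand of $\widetilde C$, a contradiction.
\end{proof}

\subsection{Classification and Cancellation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:stable} and Proposition \ref{prop:exist}, the given module is $H_1(C)$ for a minimal complex $C$, which is closed by Proposition \ref{prop:closed}. If $U=0$, then $V=0$ and $H_1(C)$ is free.

Otherwise $C$ has excess one, at a label $y$ with sides $i$ and $i'$. As $V$ is not tight, $a_iV$ and $a_{i'}V$ are distinct hyperplanes of $E_y$. Let $\lambda$ be a functional with kernel $a_{i'}V$. All end maps of $C^\lambda$ are bijective, so the rule $x\cdot\tau_x^+e=\tau_x^-e$, for edge vectors $e$ of $C^\lambda$, makes $U$ into a $K[F]$-module $M$.

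For $v\in V$ we have $\kappa_{j-1}v=w_j\kappa_jv$ for all $j\ne i$. If $v$ is a face of $C^\lambda$, this holds for $j=i$ as well. So $\kappa_0$ maps the face space of $C^\lambda$ onto a hyperplane of $M$ that is fixed by $w$.

Suppose that $w$ acts trivially on $M$. Then the relations for $j\ne i$ imply the one for $j=i$, for every $v\in V$. So $\tau_y^-=y\tau_y^+$ on $a_iV+a_{i'}V=E_y$. It follows that $0$ is saturated in $C$, which is false. Therefore $w-1$ has rank one, $C^\lambda\cong C(M)$, and $H_1(C)\cong P(M)$.

It remains to see that $M$ is irreducible. A submodule $M_0\subseteq M^w$ is a tight subspace of $C(M)$, which is face-exposable, so $M_0=0$. A submodule $M_0\not\subseteq M^w$ contains the line $(w-1)M$. Then $M/M_0$ is a quotient of $M_N=H_0(C)=0$, so $M_0=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cancel}]
Take minimal complexes for $P$ and $P'$. Each is closed and has positive excess, by Proposition \ref{prop:excess} if it has vertices and because its homology is nonzero otherwise. Their direct sum is closed and exposable, with invariants $d$ and $s\ge2$.

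Let $d''$ and $s''$ be the invariants of a minimal complex for $P\oplus P'$, so that $d''\le d$. Computing the rank of $P\oplus P'$ in two ways by Lemma \ref{lem:stablyfree} gives
\[
(n-2)d''+s''=(n-2)d+s.
\]
Hence $s''\ge2$. By Proposition \ref{prop:excess}, $d''=0$, and so $P\oplus P'$ is free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ranks}]
The first assertion follows from Theorem \ref{thm:main} and Proposition \ref{prop:PM}. In the orientable case $|\chi|=2g-2$, and $d\ge2$ because $w$ is a product of commutators.

For the second, a subgroup of index $k\ge2$ is the group of a closed surface of Euler characteristic $k\chi$. Over it, $P$ has rank $kr$. This number is not of the form $1+dk|\chi|$.
\end{proof}

\section{Head Terms in the Hyperbolic Plane}\label{sec:heads}

From now on $\chi<0$. In this section we prove Theorem \ref{thm:sharp}.

\subsection{The Punctured Plane}

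\begin{lem}\label{lem:systole}
$\Sigma$ has a hyperbolic metric in which every closed geodesic has length at least $\ell$, where $\cosh\ell=3$.
\end{lem}

\begin{proof}
First let $\chi=-1$. Take a right-angled hexagon with three alternate sides of length $\ell$. By the hexagon and pentagon formulas \cite[Chapter 2]{Buser}, the other three sides have length $t$, and opposite sides are at distance $h$, where
\[
\cosh t=\frac{\cosh\ell}{\cosh\ell-1}=\frac32,\qquad\cosh h=\sinh\ell\,\sinh t=\sqrt{10}.
\]
In particular $2t>\ell$ and $h>\ell$. Double the hexagon along the sides of length $t$, the \emph{seams}, to get a pair of pants. Identify antipodal points on each cuff. The result is $\Sigma$, and the cuffs become closed geodesics of length $\ell$.

Consider a closed geodesic that does not run along a cuff. If it misses the cuffs, it meets all three seams, which are at distance $\ell$ from each other. If it contains an arc between two different cuffs, it contains two such arcs, each of length at least $t$. Otherwise it contains an arc from a cuff to itself, and this arc meets the opposite seam, at distance $h$. In all cases its length is at least $\ell$.

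Every other $\Sigma$ covers this surface, whose group is $\langle a,b,c\mid a^2b^2c^2\rangle$. Indeed, the orientation-reversing element $abc$ dies under each map to $\mathbb{Z}$. The finite cyclic covers coming from such a map therefore realize all non-orientable surfaces with $\chi<0$, and their orientation covers realize the orientable ones.
\end{proof}

Fix such a metric and write $\Sigma=\Gamma\backslash\HH$. Let $p\in\Sigma$ be an interior point of the face, and call the points of its preimage $\Lambda\subset\HH$ \emph{punctures}. Distinct punctures are at distance at least $\ell$. For an open set $O\subseteq\HH$, put $O^\circ=O\setminus\Lambda$.

A pseudo-reflection module $M$ defines a local system $\LL$ on $\Sigma\setminus\{p\}$, which we pull back to $\HH^\circ$. The space $\HH^\circ$ deformation retracts equivariantly onto the Cayley graph of $\Gamma$, whose chain complex with coefficients in $\LL$ is the map $\partial_1$ of $C(M)$. Hence $P:=P(M)$ is the quotient of $H_1(\HH^\circ;\LL)$ by the \emph{peripheral classes}, namely those carried by small discs around the punctures.

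Let $P_O\subseteq P$ be the image of $H_1(O^\circ;\LL)$. We use a standard fact of plane topology: if $O'\subseteq O$ are bounded simply connected domains containing the same punctures, then $\pi_1(O'^\circ)\to\pi_1(O^\circ)$ is an isomorphism. In particular $P_{O'}=P_O$.

Given a base point $q$, identify $N$ with $\pi_1(\HH^\circ,q)$ and $M$ with the fiber at $q$. For $H\le N$, let $P_H$ be the image of $H_1(H;M)$ in $P$. If $O^\circ$ is connected, contains $q$, and its fundamental group has image $H$, then $P_O=P_H$. A \emph{meridian} is an element of $N$ that is freely homotopic to a small circle around a puncture. The rank-one hypothesis enters only through the next lemma.

\begin{lem}\label{lem:exchange}
Let $H\le H'\le N$ and let $\mu$ be a meridian. If $f\in P_{\langle H,\mu\rangle}\setminus P_H$, then $P_{\langle H',\mu\rangle}=P_{H'}+Kf$.
\end{lem}

\begin{proof}
Recall that $H_1(H;M)$ is the kernel of the natural map $I_H\otimes_{K[H]}M\to M$, where $I_H$ is the augmentation ideal. Let $W$ be the quotient of $I_N\otimes_{K[N]}M$ by the peripheral classes, so that $P=\ker(W\to M)$. Let $W_H$ be the span of the elements $(h-1)\otimes m$ with $h\in H$. Then $P_H=P\cap W_H$. The identity
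\[
(h_1h_2-1)\otimes m=(h_1-1)\otimes h_2m+(h_2-1)\otimes m
\]
shows that $W_{\langle H,\mu\rangle}=W_H+W_{\langle\mu\rangle}$, and likewise for $H'$. Moreover $W_{\langle\mu\rangle}$ is a quotient of the line $M/M^\mu$.

Write $f=z+z'$ with $z\in W_H$ and $z'\in W_{\langle\mu\rangle}$. Since $f\notin P_H$, the vector $z'$ is nonzero and spans $W_{\langle\mu\rangle}$. So each $f'\in P_{\langle H',\mu\rangle}$ satisfies $f'-cf\in P\cap W_{H'}=P_{H'}$ for some $c\in K$.
\end{proof}

\subsection{Head Terms and Orbit Reduction}

Fix a root $o\in\HH$, and expose the punctures in order of their distance from $o$. This order is not $\Gamma$-invariant. For $0\ne f\in P$, let
\[
\rad(f)=\inf\{\rho:f\in P_{B(o,\rho)}\},
\]
where $B(o,\rho)$ is the open disc. This number is positive, since a small disc carries only peripheral classes. Put $B=B(o,\rad(f))$. Cycles have compact support, so $f\notin P_B$.

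For a small $\epsilon>0$ and a set $A$ of punctures on $\partial B$, let
\[
B_A=B\cup\bigcup_{a\in A}B(a,\epsilon).
\]
If $A$ consists of all the punctures on $\partial B$, then $B_A$ has the same punctures as $B(o,\rad(f)+\epsilon)$, so $f\in P_{B_A}$.

\begin{defn}
\textbf{(Head Terms \& Tails)} Fix a minimal set $A$ with $f\in P_{B_A}$. It is nonempty, and we call its elements the \emph{head terms} of $f$. The \emph{tail} of a head term $a$ is the unit vector at $a$ pointing to $o$, projected to $T_p\Sigma$.
\end{defn}

A homeomorphism $\psi$ of $\HH$ that commutes with $\Gamma$ carries $(\Lambda,\LL)$ to another pair of the same kind, and induces an isomorphism between the associated modules. We always measure $\rad(\psi f)$ from the same root $o$. Just as orbit reduction replaces an element of $K[F]$ by a smaller translate, we use these maps to make $f$ small.

\begin{lem}\label{lem:orbit}
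\textbf{(Orbit Reduction)} Let $0\ne f\in P$. After transporting everything by a suitable $\psi$, every unit vector $\eta\in T_p\Sigma$ makes an angle of at least $\pi/2$ with the tail of some head term of $f$.
\end{lem}

\begin{proof}
For $z\in\Sigma$, let $m(z)$ be the least value of $\rad(\psi f)$ over all $\psi$ that carry $\Lambda$ to the preimage of $z$. Such maps exist, by lifting an isotopy of $\Sigma$. The least value is attained, because each value is the distance from $o$ to a point of that preimage.

If $z$ and $z'$ are close, their preimages are matched by an equivariant homeomorphism that moves all points by a uniformly small amount. So $m$ is continuous, and it attains a minimum on the compact surface $\Sigma$. We may therefore assume that no $\psi$ decreases $\rad(f)$.

Suppose that $\eta$ makes an acute angle with every tail. Represent $f$ by a cycle in $B_A^\circ$. Let $\psi$ push all punctures a short distance in the direction $\eta$, and be supported in discs so small that they miss this cycle. All head terms move into $B$, so $B$ and $B_A$ contain the same points of $\psi\Lambda$. Hence $\psi f$ is carried by $B$, and $\rad(\psi f)<\rad(f)$. This is a contradiction.
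\end{proof}

\subsection{Non-Vanishing}

Call a linear functional $\xi\colon P\to K$ \emph{bounded} if it vanishes on $P_{\HH\setminus D}$ for some closed disc $D$. Transport by $\psi$ preserves this property.

\begin{prop}\label{prop:nonvanishing}
Let $0\ne f\in P$ and let $\xi\ne0$ be bounded. Then $\xi(gf)\ne0$ for some $g\in\Gamma$.
\end{prop}

\begin{proof}
We may assume that the conclusion of Lemma \ref{lem:orbit} holds.

\emph{Step 1: a head term for $\xi$.} Choose $o'\notin\Lambda$ that is not equidistant from any two punctures. Let $O_\rho$ be the complement of the closed disc of radius $\rho$ about $o'$, and let $\rho'$ be the infimum of those $\rho$ with $\xi(P_{O_\rho})=0$. It is positive, because $P_{O_\rho}=P$ for small $\rho$. Put $O=O_{\rho'}$ and $D'=\HH\setminus O$. Cycles have compact support, so $\xi(P_O)=0$.

The circle $\partial D'$ contains at most one puncture. For small $\delta>0$, apply van Kampen's theorem to $O$ and a thin annulus around $\partial D'$. It shows that $\pi_1(O_{\rho'-\delta}^\circ)$ is generated by $\pi_1(O^\circ)$ together with a small loop around that puncture, if there is one. Since $\xi$ does not vanish on $P_{O_{\rho'-\delta}}$, there is one, and we denote it by $b$.

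\emph{Step 2: positioning $f$.} Let $\eta$ be the projection of the unit vector at $b$ pointing to $o'$. Choose a head term $a$ of $f$ whose tail makes an angle of at least $\pi/2$ with $\eta$, and choose $g\in\Gamma$ with $ga=b$. Replace $f$, $o$, $B$ and $A$ by their $g$-translates, and let $\rho$ be the radius of $B$. Now $b\in A$ and $\angle\,obo'\ge\pi/2$. We must show that $\xi(f)\ne0$.

\emph{Step 3: $b$ is the only puncture in $\overline B\cap D'$.} Let $c\ne b$ be a puncture in $\overline B$, and put $t=d(b,c)\ge\ell$. The law of cosines gives
\[
\cosh\rho\ \ge\ \cosh\rho\cosh t-\sinh\rho\sinh t\,\cos\angle\,obc,
\]
and so $\cos\angle\,obc>\tanh(t/2)\ge1/\sqrt2$. Thus $\angle\,obc<\pi/4$. If also $c\in D'$, then $\angle\,o'bc<\pi/4$ in the same way, contradicting $\angle\,obo'\ge\pi/2$.

\emph{Step 4: if $c\in\overline B\setminus D'$, then the segment $[o,c]$ misses $D'$.} The law of cosines at $b$ gives $\cosh d(o,o')\ge\cosh\rho\cosh\rho'$, so $o\notin D'$. If the segment met $D'$, then its closest point $z$ to $o'$ would be an interior point. We would then have
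\[
\cosh d(o,o')=\cosh d(o,z)\cosh d(z,o')<\cosh\rho\cosh\rho',
\]
a contradiction.

\emph{Step 5: conclusion.} Choose the base point $q\neq b$ on $[o,b]$, very near $b$. The angle condition gives $q\in B\setminus D'$. Let $\mu$ be the circle about $b$ through $q$. Put $B^-=B_{A\setminus\{b\}}$, and let $H$ and $H'$ be the images in $N$ of $\pi_1((B^-)^\circ,q)$ and $\pi_1(O^\circ,q)$.

By Steps 3 and 4, the segments from $o$ to $q$ and to the punctures of $B^-$ lie in $B^-\cap O$. A thin neighborhood of their union is a star-shaped domain in $B^-\cap O$ with the same punctures as $B^-$. Hence $H\le H'$.

By van Kampen's theorem, the image of $\pi_1(B_A^\circ,q)$ is $\langle H,\mu\rangle$. So $f\in P_{\langle H,\mu\rangle}\setminus P_H$, by the minimality of $A$. Lemma \ref{lem:exchange} and Step 1 now give
\[
P_{O_{\rho'-\delta}}=P_{\langle H',\mu\rangle}=P_O+Kf.
\]
The functional $\xi$ vanishes on $P_O$ but not on the left-hand side. Therefore $\xi(f)\ne0$.
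\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\theta\colon P\to\A$ be a nonzero homomorphism, and let $\xi(f)$ be the coefficient of the identity in $\theta(f)$. Then $\theta(f)=\sum_g\xi(g^{-1}f)\,g$, so $\xi\ne0$.

Since $M_N=0$, the map $\partial_1$ of $C(M)$ is onto, and its kernel is a direct summand of the free module of $1$-chains. The composite $\ker\partial_1\to P\to\A$ therefore extends to all $1$-chains. Consequently $\xi$ is given by a cochain supported on finitely many edges of the Cayley graph. The retraction of $\HH^\circ$ onto that graph moves points a bounded distance, so $\xi$ is bounded. By Proposition \ref{prop:nonvanishing}, $\theta(f)\ne0$ for every $f\neq0$.

If $P=P_1\oplus P_2$ with $P_1\ne0$, then the projective module $P_1$ has a nonzero homomorphism to $\A$. Its extension by zero is injective, so $P_2=0$. Thus $P$ is indecomposable. Its rank is $1+|\chi|\dim M\ge2$, so it is not free.
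\end{proof}

\end{document}
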